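\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[matrix,arrow]{xy}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Wr}{Wr}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\be}{\mathbf e}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Iitaka conjecture $C_{n,m}$ for foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the numerical form of the Iitaka conjecture $C_{n,m}$ for foliations of every rank in every dimension, with no assumption on the singularities or on the leaves. For tangent foliations the statement is, by abundance, $C_{n,m}$ itself. It follows from a sharp inequality between volumes. We also show that the version with the Kodaira dimension fails for foliations.
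\end{abstract}

\maketitle

\section{Introduction}

All varieties are defined over $\C$. Throughout, $f\colon X\to Z$ is a surjective morphism with connected fibres between smooth projective varieties of dimensions $n>m>0$, and $V$ is a very general fibre. Our starting point is the following statement, known as $C_{n,m}$.

\begin{conj}[Iitaka]\label{c-iitaka}
We have $\kappa(X)\ge \kappa(V)+\kappa(Z)$.
\end{conj}

Building on the work of Kawamata, Koll\'ar and Viehweg, Birkar \cite{B} proved this when $n\le 6$, the decisive case being $m=2$ and $\kappa(V)=0$. Cao and P\u aun \cite{CaoP} treated abelian bases, Cao \cite{Cao} surface bases, and Chang \cite{Chang} most cases with $n=7$. In September 2026 OpenAI proved the whole conjecture \cite{O1}, as well as its orbifold and logarithmic forms \cite{O2} and the form with variation \cite{O3}. Fu and Xiao \cite{FX} have given an analytic proof. Good minimal models are now also known to exist, by OpenAI \cite{O4} and Hu--Ji--Liu \cite[Theorem 1.1]{HJL}. So the Kodaira dimension of a variety equals its numerical dimension, and $C_{n,m}$ can be stated with either invariant.

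A variety can be regarded as a foliation with one leaf. For other foliations the two invariants differ, so $C_{n,m}$ has two possible extensions. We prove that the numerical one always holds and that the other one is false.

A foliation $\cF$ on $X$ is a saturated subsheaf of $T_X$ closed under the Lie bracket, and $K_\cF$ is the dual of its determinant. For a $\Q$-divisor $A$ on $X$ put
$$
\vol(\cF,A)=\inf_{\pi\colon X'\to X}\vol(K_{\cF'}+\pi^*A),
$$
where $\pi$ runs over the birational morphisms from smooth projective varieties and $\cF'$ is the induced foliation. Taking $A$ ample and $\epsilon>0$ rational, define the \emph{numerical dimension}
$$
\nu(\cF)=n-\limsup_{\epsilon\to 0}\frac{\log\vol(\cF,\epsilon A)}{\log\epsilon},
$$
with $\nu(\cF)=-\infty$ if one of these volumes is zero. This is a birational invariant. If $\cF$ has canonical singularities, then $\vol(\cF,A)=\vol(K_\cF+A)$, and $\nu(\cF)$ is the numerical dimension of $K_\cF$ defined by volumes (cf.\ \cite{Les}). If in addition $K_\cF$ is nef, it is the largest $k$ with $K_\cF^k\not\equiv 0$.

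We say that $f$ \emph{maps $\cF$ onto} a foliation $\cG$ on $Z$ if $df(\cF)=f^*\cG$ at the generic point of $X$. We write $\cF_V$ for the foliation induced on $V$ by $\cF\cap\ker df$.

\begin{thm}\label{t-main}
Let $\cF$ and $\cG$ be foliations on $X$ and $Z$ such that $f$ maps $\cF$ onto $\cG$. Then
$$
\nu(\cF)\ge \nu(\cF_V)+\nu(\cG).
$$
\end{thm}

\begin{thm}\label{t-volume}
Under the assumptions of Theorem \ref{t-main}, let $A$ be a nef $\Q$-divisor on $X$ and $B$ a $\Q$-divisor on $Z$. Then
$$
\vol(\cF,A+f^*B)\ge \binom{n}{m}\vol(\cF_V,A|_V)\,\vol(\cG,B).
$$
\end{thm}

Products show that both inequalities are sharp. We prove them more generally for logarithmic pairs, and with $K_\cF$ replaced by the adjoint divisor $tK_\cF+(1-t)K_X$ (cf.\ \cite{PS}) for any rational $t\in[0,1]$. The precise setting is given in Section 2.

For $\cF=T_X$, numerical subadditivity is due to Nakayama \cite[V.4.1]{Nak} and, with a boundary, to Fujino \cite{Fuj}. Theorem \ref{t-volume} with $\cF=T_X$ and $A=B=0$ is Kawamata's product formula \cite{Kaw}. For foliations with transcendental leaves, the closest earlier result that we know of is the theorem of Campana and P\u aun \cite{CP} that $K_\cF$ is pseudo-effective unless $X$ is covered by rational curves tangent to $\cF$.

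Let $\kappa(\cF)$ be the Iitaka dimension of the ring of those pluricanonical forms of $\cF$ which are regular on every model $X'$. It equals $\kappa(K_\cF)$ if $\cF$ has canonical singularities.

\begin{cor}\label{c-kappa}
Under the assumptions of Theorem \ref{t-main}, if $\nu(\cF)=\kappa(\cF)$, then
$$
\kappa(\cF)\ge\kappa(\cF_V)+\kappa(\cG).
$$
\end{cor}
\begin{proof}
Combine Theorem \ref{t-main} with Lemma \ref{l-kappa}(1).
\end{proof}

The hypothesis holds for $\cF=T_X$ by Lemma \ref{l-kappa}(2), and the conclusion is then Conjecture \ref{c-iitaka} for all $n$. This deduction uses the existence of good minimal models, so it is not an independent proof of $C_{n,m}$. The proofs of our theorems use none of the results of 2026.

The hypothesis of the corollary cannot be dropped, even in the dimensions which were decisive in \cite{B}.

\begin{thm}\label{t-example}
There is a smooth $f\colon X\to Z$ with $n=6$, $m=2$ and abelian fibres, together with a regular foliation $\cF$ of rank one which $f$ maps onto the zero foliation $\cG$, such that
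$$
\kappa(\cF)=-\infty,\qquad \kappa(\cF_V)=\kappa(\cG)=0.
$$
\end{thm}

The example rests on the same vanishing as the Hilbert modular foliations of Brunella and McQuillan \cite{Br,McQ}. We do not know whether the inequality for $\kappa$ holds when $\cG=T_Z$, or for the adjoint divisors with $0<t<1$.

The main step is a weak positivity theorem for families of foliations, Theorem \ref{t-positivity}. Its proof needs neither Hodge theory nor vanishing theorems of Kodaira type. We measure the twist from $Z$ which is needed to extend a section from $V$ to $X$. Wronskians along the leaves show that, asymptotically, logarithmic forms need no twist. A tower of blow-ups then shows that pluricanonical forms are nearly integral over logarithmic forms, and this replaces resolution of singularities of the foliation. The use of Wronskians to obtain positivity goes back to Arakelov's work on families of curves \cite{Ar}. Determinants of jets also appear, for a different purpose, in \cite{HJL}.

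\section{Preliminaries}

\emph{Volumes.}
We write line bundles additively, and $0\in\N$. We use the following facts from \cite[\S 2.2, \S 11.4]{Laz}. The volume is continuous, homogeneous and invariant under birational pullback. It does not decrease on adding a pseudo-effective divisor, or on pushing forward by a birational morphism. By Fujita's theorem, if $L$ is big on a variety of dimension $d$, then $\vol(L)=\limsup M_j^d/j^d$, where $M_j$ is the free part of $|jL|$ on a resolution of this system.

\medskip
\emph{Foliations on pairs.}
A \emph{pair} $(X,\Delta)$ is a smooth projective variety with a reduced simple normal crossing divisor, possibly zero. A \emph{model} of it is a pair $(X',\Delta')$ with a birational morphism $\pi\colon X'\to X$ such that $\Delta'=\pi^{-1}(\Delta)$.

Let $\cF$ be a foliation of rank $r\ge 0$. The sheaf $\cF\cap T_X(-\log\Delta)$ is saturated in $T_X(-\log\Delta)$, hence is a subbundle in codimension one. Let $K_{\cF,\Delta}$ be the dual of its determinant. Then $K_\cF\subseteq K_{\cF,\Delta}$, and restriction of forms gives a map
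$$
\Omega_X^r(\log\Delta)\longrightarrow K_{\cF,\Delta}
$$
which is surjective in codimension one. The rational sections of $K_{\cF,\Delta}$ are the rational $r$-forms along $\cF$, and we use this to compare these line bundles on different models. In particular $\pi_*K_{\cF',\Delta'}=K_{\cF,\Delta}$ as divisors. We say that $\cF$ has \emph{canonical singularities} if $\pi^*K_\cF\subseteq K_{\cF'}$ for all $\pi$.

Fix a rational number $t\in[0,1]$ and put
$$
K^t_{\cF,\Delta}=tK_{\cF,\Delta}+(1-t)(K_X+\Delta).
$$
Define $\vol(\cF,A)$ as the infimum of $\vol(K^t_{\cF',\Delta'}+\pi^*A)$ over all models, and define $\nu(\cF)$ by the same formula as before. We prove Theorems \ref{t-main} and \ref{t-volume} with these definitions, for any pairs $(X,\Delta)$ and $(Z,\Theta)$ with $f^{-1}(\Theta)\subseteq\Delta$. The fibre carries the boundary $\Delta_V=\Delta|_V$, and the same $t$ is used on $X$, $V$ and $Z$. The introduction describes the case $\Delta=0$, $\Theta=0$, $t=1$.

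Any two models are dominated by a third, and the volumes in the infimum do not increase on passing to a higher model. Hence $\vol(\cF',\pi^*A)=\vol(\cF,A)$. If $A$ and $A'$ are big, then $cA-A'$ is big for $c\gg0$. So $\nu(\cF)$ can be computed with any big $A$ on any model.

\medskip
\emph{Kodaira dimension.}
In the next lemma $\Delta=0$ and $t=1$. Its second part uses the theorem \cite{O4}, \cite[Theorem 1.1]{HJL} that a smooth projective variety with pseudo-effective canonical divisor has a good minimal model.

\begin{lem}\label{l-kappa}
$(1)$ For every foliation, $\kappa(\cF)\le\nu(\cF)$.

$(2)$ We have $\nu(T_X)=\kappa(T_X)=\kappa(X)$.
\end{lem}
\begin{proof}
(1) Suppose that $k=\kappa(\cF)\ge0$. Choose sections of some $jK_\cF$, regular on all models, which define a map with image of dimension $k$. Let $M$ be the free part of this system on a resolution. On every higher model $jK_{\cF'}-M$ is effective. So $\vol(\cF,\epsilon A)\ge (M/j+\epsilon A)^n\ge c\epsilon^{n-k}$ for some $c>0$.

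(2) Clearly $\kappa(T_X)=\kappa(X)$. If $K_X$ is not pseudo-effective, all three numbers are $-\infty$. Otherwise let $Y$ be a good minimal model and $A$ an ample divisor on $Y$. Computing on a common resolution, we get $\vol(T_X,\epsilon A)\le (K_Y+\epsilon A)^n=O(\epsilon^{n-\kappa(X)})$.
\end{proof}

\medskip
\emph{Wronskians.}
Let $\cF$ be a foliation of rank $r$ and $L$ a line bundle. For $k\ge1$ put
$$
\mu=\binom{k+r}{r},\qquad \lambda=\binom{k+r}{r+1}=\frac{k\mu}{r+1}.
$$
Near a regular point of $\cF$, choose a frame of $L$ and analytic coordinates $(x_1,\dots,x_r,y)$ in which the leaves are the level sets of $y$. For sections $s_1,\dots,s_\mu$ of $L$ set
$$
\Wr_k(s_1,\dots,s_\mu)=\det\big(\partial_x^\gamma s_i\big)_{|\gamma|\le k,\ 1\le i\le\mu}\cdot(dx_1\wedge\dots\wedge dx_r)^{\lambda}.
$$
This is the exterior product of the $k$-jets of the $s_i$ along the leaves. The bundle of such jets has a filtration with quotients $\mathrm{Sym}^j\cF^*\otimes L$ for $0\le j\le k$, so its determinant is $\mu L+\lambda K_\cF$. Thus $\Wr_k$ is a well defined section of $\mu L+\lambda K_\cF$. It extends over the singular locus of $\cF$, which has codimension at least two. We regard it as a section of $\mu L+\lambda K_{\cF,\Delta}$.

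Let $q_0,\dots,q_r$ be nonzero sections of one line bundle and put $g_i=q_i/q_0$. Their \emph{Jacobian} is $J=\Wr_1(q_0,\dots,q_r)=q_0^{r+1}dg_1\wedge\dots\wedge dg_r$, with the forms restricted to $\cF$. Hence
\begin{equation}\label{e-log}
\frac{dg_1}{g_1}\wedge\dots\wedge\frac{dg_r}{g_r}=\frac{J}{q_0\cdots q_r}.
\end{equation}
We call the left side a \emph{logarithmic form along} $\cF$. Any nonzero rational functions $g_1,\dots,g_r$ arise in this way from sections of a multiple of a given ample divisor.

If $J\ne0$, then for a section $w$ of any line bundle we have
\begin{equation}\label{e-wronskian}
\Wr_k\big((w\,q_0^{\alpha_0}\cdots q_r^{\alpha_r})_{|\alpha|=k}\big)=c\,w^{\mu}J^{\lambda},\qquad c\in\C^*.
\end{equation}
Indeed, at a general point we can take $wq_0^k$ as the frame and $x_i=g_i$. The matrix $(\partial^\gamma x^\beta)$ is then triangular with diagonal entries $\beta!$.

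\medskip
\emph{Subadditive functions.}
The next lemma is an elementary case of a construction from the theory of Okounkov bodies \cite{BC,WN}. Let $\be_1,\dots,\be_p$ be the standard basis of $\R^p$, and let $|\cdot|$ be the sum of the absolute values of the coordinates.

\begin{lem}\label{l-convex}
Let $\phi\colon\N^p\to\R_{\ge0}$ be subadditive, with $\phi(0)=0$. There is a continuous convex function $\Phi$ on $\R_{>0}^p$, homogeneous of degree one, with the following properties.

$(1)$ $\Phi(b)\le\phi(b)$ for all $b\in\Z^p_{>0}$.

$(2)$ $\phi(b)=\Phi(b)+o(|b|)$ as $|b|\to\infty$, uniformly for $b/|b|$ in a compact subset of $\R_{>0}^p$.

$(3)$ $\Phi$ is differentiable on a dense set. If $\ell$ is its differential at a point $a$, then $\ell(a)=\Phi(a)$ and $\ell(\be_i)\le\phi(\be_i)$.
\end{lem}
\begin{proof}
For rational $a$ let $\Phi(a)=\inf\phi(ja)/j=\lim\phi(ja)/j$, where $j$ runs over the positive integers with $ja$ integral. This function is homogeneous and subadditive, and $0\le\Phi(a)\le C|a|$ with $C=\max\phi(\be_i)$. So it is convex and locally Lipschitz, and it extends to $\R^p_{>0}$. Property (1) is clear.

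For (2), suppose that $|b_j|\to\infty$ and $b_j/|b_j|\to a\in\R^p_{>0}$. Take a rational $a'$ with $0<a'_i<a_i$ for all $i$, and $N$ with $Na'$ integral. For large $j$ we have $b_j=\lfloor |b_j|/N\rfloor Na'+c_j$ with $c_j\in\N^p$. Therefore
$$
\limsup\phi(b_j)/|b_j|\le\phi(Na')/N+C|a-a'|.
$$
Let $N\to\infty$ and then $a'\to a$, and use (1).

Finally, a convex function is differentiable almost everywhere. The rest of (3) follows from homogeneity and from the inequality $\Phi(a+s\be_i)\le\Phi(a)+s\phi(\be_i)$ for $s>0$.
\end{proof}

\section{Proofs}

Let $(X,\Delta)$ be a pair and put $d=n-m$. Let $\cT=\ker df$, which is a foliation of rank $d$, and let $\cH\subseteq\cT$ be a foliation of rank $r$. A closed subset of codimension at least two in $X$ meets a general fibre in codimension at least two. So $\cH$ induces a foliation $\cH_V$ on $V$, and
$$
K_{\cH,\Delta}|_V=K_{\cH_V,\Delta_V},\qquad K_{\cT,\Delta}|_V=K_V+\Delta_V.
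$$
Put $D=tK_{\cH,\Delta}+(1-t)K_{\cT,\Delta}$.

\begin{thm}\label{t-positivity}
For a nef $\Q$-divisor $A$ on $X$ and a $\Q$-divisor $B$ on $Z$,
$$
\vol(D+A+f^*B)\ge\binom nm\vol(\cH_V,A|_V)\,\vol(B).
$$
\end{thm}

The left side is continuous in $A$, and the right side does not decrease when an ample divisor is added to $A$. So we may assume that $A$ is ample. The following notation is fixed until the end of the proof.

Let $A_0$ be a very ample multiple of $A$ such that $K_{\cT,\Delta}+A_0$ is globally generated. Consider the $\N^3$-graded domain
$$
R=\bigoplus_{(a,b,c)\in\N^3}H^0\big(V,(aK_{\cH,\Delta}+bK_{\cT,\Delta}+cA_0)|_V\big),
$$
and fix a nonzero $\eta\in R$ of degree $(0,1,1)$. The ring $R$ lies in the graded ring of all rational sections of the same line bundles. Let $\cA$ be the graded $\C$-subalgebra of the latter generated by
\begin{itemize}
\item the logarithmic forms along $\cH_V$, in degree $(1,0,0)$;
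\item the logarithmic forms along $T_V$, in degree $(0,1,0)$;
\item the restrictions to $V$ of elements of $H^0(X,A_0)$, in degree $(0,0,1)$.
\end{itemize}
We omit the notation for pullback to models of $V$.

\begin{lem}\label{l-integral}
For every integer $N\ge1$ there is a model $(W,\Delta_W)$ of $(V,\Delta_V)$ with the following property. For all $(a,b,c)\in\N^3$ and all
$$
s\in H^0\big(W,aK_{\cH_W,\Delta_W}+b(K_W+\Delta_W)+cA_0\big)\subseteq R,
$$
the element $s^N\eta^a$ is integral over $\cA$.
\end{lem}
\begin{proof}
We construct a tower of models $(W_i,\Delta_i)$, starting from $(W_0,\Delta_0)=(V,\Delta_V)$. Write $K_i=K_{\cH_{W_i},\Delta_i}$ and $P_i=K_{W_i}+\Delta_i$. Choose $\pi\colon W_{i+1}\to W_i$ so that the image of $\Omega^r_{W_i}(\log\Delta_i)\to K_i$ generates an invertible sheaf $I_i$ on $W_{i+1}$. We claim that
\begin{equation}\label{e-tower}
K_{i+1}\subseteq I_i+P_{i+1}-P_i
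\end{equation}
as sheaves of rational sections on $W_{i+1}$.

Both sides are invertible, so it is enough to check this at the generic point of a prime divisor. There we have an inclusion
$$
\pi^*\Omega^1_{W_i}(\log\Delta_i)\subseteq\Omega^1_{W_{i+1}}(\log\Delta_{i+1})
$$
of free modules of rank $d$ over a discrete valuation ring. Its determinant $\theta$ is an equation of $P_{i+1}-P_i$. Putting the inclusion in diagonal form, we see that
$$
\theta\cdot\Omega^r_{W_{i+1}}(\log\Delta_{i+1})\subseteq\pi^*\Omega^r_{W_i}(\log\Delta_i).
$$
Restriction to the foliation gives $\theta K_{i+1}\subseteq I_i$, which is \eqref{e-tower}.

Take $W=W_N$. For $0\le i<N$, the section $s$ pushes forward to a section of $aK_{i+1}+bP_{i+1}+cA_0$ on $W_{i+1}$. By \eqref{e-tower} it is a section of
$$
aI_i+a(P_{i+1}-P_i)+bP_{i+1}+cA_0.
$$
Pull these $N$ sections back to $W$ and multiply them. The terms $a(P_{i+1}-P_i)$ telescope. Since $\eta$ is a section of $P_0+A_0$, we find that $s^N\eta^a$ is a section of
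$$
a\sum_{i=0}^{N-1}I_i+aP_N+b\sum_{i=1}^{N}P_i+(Nc+a)A_0.
$$

Zariski locally, $\Omega^1_{W_i}(\log\Delta_i)$ has a frame consisting of forms $dg/g$. Indeed, in local parameters adapted to $\Delta_i$ we take $g=x_j$ if $x_j$ defines a boundary component, and $g=1+x_j$ otherwise. So each of $I_i$, $P_i$ and $A_0$ is locally generated by generators of $\cA$. It follows that $s^N\eta^a$ is a section of the $\cO_W$-module $\mathcal M$ generated by finitely many elements $y_1,\dots,y_h\in\cA$ of the same degree as $s^N\eta^a$. After a further blow-up, $\mathcal M$ is invertible and globally generated by the $y_j$. Then $\bigoplus_kH^0(\mathcal M^{\otimes k})$ is a finite module over $\C[y_1,\dots,y_h]$, and the lemma follows.
\end{proof}

Write $V=f^{-1}(z)$. Fix a very ample line bundle $Q$ on $Z$ and a generator of its fibre at $z$. For a homogeneous $s\in R$, with corresponding line bundle $L$ on $X$, define
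$$
\delta(s)=\min\{j\in\N\mid \text{$s$ extends to a section of $L+jf^*Q$ on $X$}\}.
$$
This number is finite. Indeed, $z$ is very general, so $f_*L\otimes\C(z)\to H^0(V,L|_V)$ is surjective for each of our countably many $L$, and $f_*L\otimes Q^{\otimes j}$ is globally generated for $j\gg0$. As $Q$ is globally generated, $s$ extends for every $j\ge\delta(s)$. Thus $\delta$ is unchanged by nonzero scalars, and
\begin{equation}\label{e-delta}
\delta(ss')\le\delta(s)+\delta(s'),\qquad \delta(s+s')\le\max\{\delta(s),\delta(s')\},
\end{equation}
where $s$ and $s'$ have the same degree in the second inequality.

For Wronskians along $\cH_V$ or along $T_V$ of elements of the same degree, we also have
\begin{equation}\label{e-delta-wr}
\delta\big(\Wr_k(s_1,\dots,s_\mu)\big)\le\sum_i\delta(s_i).
\end{equation}
To see this, extend $s_i$ to a section of $L+\delta(s_i)f^*Q$. Form the Wronskian of the extensions along $\cH$, using frames of $f^*Q$ pulled back from $Z$. The transition functions of these frames are constant on the leaves, so they factor out of the columns of the determinant. We obtain a section of $\mu L+\lambda K_{\cH,\Delta}+\sum\delta(s_i)f^*Q$ which extends $\Wr_k(s_1,\dots,s_\mu)$. The same argument applies to $\cT$.

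\begin{prop}\label{p-extension}
Let $u_1,\dots,u_h\in R$ be nonzero homogeneous elements which are integral over $\cA$. Then there are a nonzero homogeneous $w\in R$ and an integer $C$ with the following property. For every integer $l\ge1$ there is an integer $k\ge1$ such that
$$
\delta\big((u_i^lw)^k\big)\le Ck\qquad\text{for all $i$.}
$$
\end{prop}
\begin{proof}
Choose a homogeneous equation of integral dependence for each $u_i$. These equations involve finitely many nonzero generators of $\cA$. Write each logarithmic form among them as in \eqref{e-log}, using sections of a multiple of $A_0|_V$. Make a list $q_1,\dots,q_p$ of nonzero homogeneous elements of $R$, with repetitions allowed. It begins with $u_1,\dots,u_h$, and continues with the generators of degree $(0,0,1)$ which occur and with all the sections and Jacobians used in \eqref{e-log}.

For $b\in\N^p$ put $q^b=\prod q_i^{b_i}$ and $\phi(b)=\delta(q^b)$. Let $\Phi$ be given by Lemma \ref{l-convex}. Fix a point $a\in\R^p_{>0}$ where $\Phi$ is differentiable, and let $\ell$ be the differential. In the first two steps $s>0$ is a small real number, $j$ is a large integer, $b=\lfloor ja\rfloor$ and $k=\lfloor js\rfloor$. For fixed $s$, all the exponent vectors which occur have their directions in a compact subset of $\R^p_{>0}$.

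\smallskip
\emph{Step 1. If $q^{\beta_0}$ is a linear combination of monomials $q^{\beta_1},\dots,q^{\beta_e}$ of the same degree, then $\ell(\beta_0)\le\max_{i\ge1}\ell(\beta_i)$.}

The element $q^{b+k\beta_0}$ is a linear combination of monomials with exponents $b+\beta_{i_1}+\dots+\beta_{i_k}$, where all the indices are at least $1$. By \eqref{e-delta}, Lemma \ref{l-convex} and convexity,
$$
\Phi(b+k\beta_0)\le\phi(b+k\beta_0)\le\max_{i\ge1}\Phi(b+k\beta_i)+o(j).
$$
Dividing by $j$ and letting $j\to\infty$ gives $\Phi(a+s\beta_0)\le\max_{i\ge1}\Phi(a+s\beta_i)$. Now subtract $\Phi(a)$, divide by $s$ and let $s\to0$.

\smallskip
\emph{Step 2. Let $\rho=r$ or $\rho=d$. If $q_i$ is the Jacobian of $q_{i_0},\dots,q_{i_\rho}$ along $\cH_V$ or $T_V$ respectively, then $\ell(\be_i)\le\ell(\be_{i_0})+\dots+\ell(\be_{i_\rho})$.}

Let $\alpha$ run over the $\mu=\binom{k+\rho}{\rho}$ vectors $\alpha_0\be_{i_0}+\dots+\alpha_\rho\be_{i_\rho}\in\N^p$ with $|\alpha|=k$. By \eqref{e-wronskian}, the Wronskian of the sections $q^{b+\alpha}$ is a nonzero multiple of $q^{\mu b+\lambda\be_i}$, where $\lambda=k\mu/(\rho+1)$. So \eqref{e-delta-wr} gives
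$$
\Phi\Big(b+\frac{k}{\rho+1}\be_i\Big)\le\frac1\mu\phi(\mu b+\lambda\be_i)\le\frac1\mu\sum_\alpha\phi(b+\alpha).
$$
By Lemma \ref{l-convex}(2), $\phi(b+\alpha)/j-\Phi(a+\alpha/j)\to0$ as $j\to\infty$, uniformly in $\alpha$. Since $|\alpha/j|\le s$, differentiability gives
$$
\Phi(a+\alpha/j)\le\Phi(a)+\ell(\alpha)/j+o(s),
$$
with an error term independent of $j$ and $\alpha$. By symmetry, the average of the vectors $\alpha$ is $\frac{k}{\rho+1}(\be_{i_0}+\dots+\be_{i_\rho})$. Dividing by $j$ and letting $j\to\infty$, we get
$$
\Phi\Big(a+\frac{s}{\rho+1}\be_i\Big)\le\Phi(a)+\frac{s}{\rho+1}\,\ell(\be_{i_0}+\dots+\be_{i_\rho})+o(s).
$$
The assertion follows on letting $s\to0$.

\smallskip
\emph{Step 3.}
Each generator of $\cA$ which occurs in our equations has been written as a Laurent monomial $q^\gamma$ with $\gamma\in\Z^p$, and we claim that $\ell(\gamma)\le0$. For a logarithmic form this is Step 2. A restriction of a section of $A_0$ has $\delta=0$, so for it the claim follows from Lemma \ref{l-convex}(3).

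Hence, for $i\le h$, the equation of $u_i$ expresses a power $u_i^e$ as a linear combination of terms $u_i^{e'}q^\gamma$ with $e'<e$ and $\ell(\gamma)\le0$. Clear the denominators by a monomial and apply Step 1. This gives $e\ell(\be_i)\le e'\ell(\be_i)$ for some $e'<e$, so $\ell(\be_i)\le0$. By Lemma \ref{l-convex}(3),
$$
\Phi(a)=\ell(a)\le\sum_{i>h}a_i\delta(q_i).
$$
This bound for $\Phi(a)$ holds on a dense set, hence for all $a\in\R^p_{>0}$ by continuity. Apply it to $a=l\be_i+(1,\dots,1)$ with $i\le h$. By Lemma \ref{l-convex}(2), the proposition holds with $w=q_1\cdots q_p$, with $C=1+\sum\delta(q_i)$, and with $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-positivity}]
We may assume that $B$ is big and that $\vol(\cH_V,A|_V)>0$. Fix a number $v$ with $0<v<\vol(\cH_V,A|_V)$ and an integer $N\ge1$. Let $W$ be given by Lemma \ref{l-integral}. The $\Q$-divisor $K^t_{\cH_W,\Delta_W}+A$ has volume greater than $v$. By Fujita's theorem, some sufficiently divisible multiple $j$ of it has nonzero sections $s_1,\dots,s_h$ whose free part $M$, on a higher model, satisfies $M^d\ge j^dv$.

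The elements $u_i=s_i^N\eta^{jt}$ are integral over $\cA$. They are sections of $NjD_N|_V$, where
$$
D_N=D+A+\frac tN(K_{\cT,\Delta}+A_0).
$$
Take $w$ and $C$ from Proposition \ref{p-extension}, and let $L_w$ be the line bundle on $X$ corresponding to the degree of $w$. Given $l$, choose $k$ as in that proposition, and put $e=klNj$ and
$$
L=eD_N+k(L_w+Cf^*Q)+A_0.
$$
Let $S\subseteq H^0(V,L|_V)$ be spanned by the products of the $(u_i^lw)^k$ with the restrictions of sections of $A_0$. Every element of $S$ extends to $X$. The system $S$ maps $V$ birationally onto its image, and its free part is $klNM+A_0$. So the image has degree at least $e^dv$. If $S^i$ denotes the span of the $i$-fold products of elements of $S$, it follows that
$$
\dim S^i\ge e^dv\,\frac{i^d}{d!}+o(i^d).
$$

Extend a basis of $S^i$ to sections of $iL$. These sections are linearly independent on $V$, hence on all nearby fibres. So their products with a basis of $H^0(Z,ieB)$ are linearly independent, where $i$ is sufficiently divisible. Thus
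$$
h^0\big(X,i(L+ef^*B)\big)\ge\dim S^i\cdot h^0(Z,ieB).
$$
Letting $i\to\infty$ and dividing by $e^n$, we obtain
$$
\vol\Big(D_N+f^*B+\frac{L_w+Cf^*Q}{lNj}+\frac{A_0}{e}\Big)\ge\binom nm v\vol(B).
$$
Here $j$, $L_w$ and $C$ do not depend on $l$. Let $l\to\infty$, then $N\to\infty$, and finally $v\to\vol(\cH_V,A|_V)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-volume}]
The infimum defining $\vol(\cF,A+f^*B)$ can be computed on a sequence of models. Replacing $(X,\Delta)$ by one of these replaces a general fibre by a model of it, and so does not change the right side of the theorem. It is therefore enough to bound $\vol(K^t_{\cF,\Delta}+A+f^*B)$ from below.

By flattening and resolution (cf.\ \cite[Lemma 7.3]{V}), there is a diagram
$$
\xymatrix{
(X',\Delta') \ar[d]_g\ar[r]^\sigma & (X,\Delta) \ar[d]^f\\
(Z',\Theta') \ar[r]^\tau & (Z,\Theta)
}
$$
where $\sigma$ and $\tau$ are models, and every prime divisor of $X'$ whose image in $Z'$ has codimension at least two is exceptional over $X$. Since $g^{-1}(\Theta')\subseteq\Delta'$, we have a map
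$$
dg\colon T_{X'}(-\log\Delta')\longrightarrow g^*T_{Z'}(-\log\Theta').
$$
Put $\cT'=\ker(T_{X'}\to g^*T_{Z'})$ and $\cH'=\cF'\cap\cT'$.

Let $U\subseteq Z'$ be the open set on which $\cG'\cap T_{Z'}(-\log\Theta')$ is a subbundle. Its complement has codimension at least two. Over $U$, the map $dg$ sends $\cF'\cap T_{X'}(-\log\Delta')$ into the pullback of this subbundle. It is generically surjective onto that pullback, and its kernel is $\cH'\cap T_{X'}(-\log\Delta')$. Taking determinants, we get a nonzero section of
$$
K_{\cF',\Delta'}-K_{\cH',\Delta'}-g^*K_{\cG',\Theta'}
$$
on $g^{-1}(U)$. The same argument applies to the triple $T_{X'},\cT',T_{Z'}$. Therefore, with $D'=tK_{\cH',\Delta'}+(1-t)K_{\cT',\Delta'}$, we have
$$
K^t_{\cF',\Delta'}+E^-\sim_\Q D'+g^*K^t_{\cG',\Theta'}+E^+,
$$
where $E^+$ and $E^-$ are effective and $E^-$ is exceptional over $X$. Push forward to $X$, and then apply Theorem \ref{t-positivity} to $g$:
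\begin{align*}
\vol(K^t_{\cF,\Delta}+A+f^*B)&\ge\vol\big(D'+\sigma^*A+g^*(K^t_{\cG',\Theta'}+\tau^*B)\big)\\
&\ge\binom nm\vol(\cF_V,A|_V)\,\vol(K^t_{\cG',\Theta'}+\tau^*B).
\end{align*}
The last factor is at least $\vol(\cG,B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
We may assume that neither term on the right is $-\infty$. Take $A$ ample on $X$ and $B$ ample on $Z$, so that $A+f^*B$ is ample. For rational $0<\epsilon<1$, Theorem \ref{t-volume} shows that $\vol(\cF,\epsilon(A+f^*B))>0$ and that
$$
\frac{\log\vol(\cF,\epsilon(A+f^*B))}{\log\epsilon}\le\frac{\log\vol(\cF_V,\epsilon A|_V)}{\log\epsilon}+\frac{\log\vol(\cG,\epsilon B)}{\log\epsilon}.
$$
Taking upper limits gives $n-\nu(\cF)\le (d-\nu(\cF_V))+(m-\nu(\cG))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-example}]
Take a totally indefinite quaternion division algebra over a real quadratic field, and a maximal order $\mathfrak o$ in it. The two real places embed $\mathfrak o$ as a lattice in $M_2(\R)^2$, and we write $x\mapsto(x_1,x_2)$ for the embedding. Let $\Gamma$ be a torsion-free congruence subgroup of the units of reduced norm one. It is an irreducible cocompact lattice in $\mathrm{SL}_2(\R)^2$, so its first projection is dense. Put $Z=\Gamma\backslash\mathbb H^2$, where $\mathbb H$ is the upper half plane.

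To $z=(z_1,z_2)\in\mathbb H^2$ attach the quotient of $\C^2\times\C^2$ by the lattice
$$
\Big\{\Big(x_1\binom{z_1}{1},\,x_2\binom{z_2}{1}\Big)\ \Big|\ x\in\mathfrak o\Big\}.
$$
If $\gamma\in\Gamma$ and $\gamma_i$ has lower row $(c_i,d_i)$, then $\gamma$ acts on this family by
$$
(z,w_1,w_2)\longmapsto\Big(\gamma z,\frac{w_1}{c_1z_1+d_1},\frac{w_2}{c_2z_2+d_2}\Big).
$$
The quotient is Kuga's family $f\colon X\to Z$ of abelian fourfolds, and $X$ is a smooth projective variety \cite{Ku}. Let $\zeta$ be the first coordinate of $w_1$. The line spanned by $\partial/\partial\zeta$ is preserved by the lattice translations and by $\Gamma$. So it defines a regular foliation $\cF\subseteq\ker df$ of rank one, which $f$ maps onto $\cG=0$.

Clearly $\kappa(\cG)=0$. On a fibre, $K_{\cF_V}$ is trivialised by the holomorphic form $d\zeta$, which is regular on every model. So $\kappa(\cF_V)=0$.

Let $k>0$. A section of $kK_\cF$ has the form $\psi\,(d\zeta)^k$. The function $\psi$ is constant on the compact fibres, so it is a holomorphic function on $\mathbb H^2$, and $\psi(\gamma z)=(c_1z_1+d_1)^k\psi(z)$. Hence
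$$
\Psi=|\psi|^2(\operatorname{Im}z_1)^k
$$
descends to $Z$, and it attains its maximum at some point $(z_1^0,z_2^0)$. By the maximum principle in the variable $z_2$, it is constant on $\{z_1^0\}\times\mathbb H$. The $\Gamma$-translates of this set are dense, so $\Psi$ is constant. If this constant were nonzero, then $\log\operatorname{Im}z_1$ would be harmonic in $z_1$, which it is not. Thus $\psi=0$ and $\kappa(\cF)=-\infty$.
\end{proof}

\end{document}
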